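\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}\newcommand{\V}{\mathbb V}\newcommand{\W}{\mathbb W}
\newcommand{\M}{\mathbb M}\newcommand{\D}{\mathbb D}
\newcommand{\cH}{\mathcal H}\newcommand{\cG}{\mathcal G}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}

\title{An isogeny theorem for function field-valued points on exceptional Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
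Let $S$ be the reduction modulo a large prime $p$ of a simple adjoint Shimura variety of real rank at least $2$, for instance one of exceptional type. We prove that two function field-valued points of $S$ with maximal monodromy and isomorphic $F$-crystals lie in the same prime-to-$p$ Hecke orbit. This analogue of the theorems of Zarhin and de Jong holds in every Newton stratum.

The main input is a rationality theorem for compatible systems over finite fields, which need not come from geometry: pairings between monodromy-invariant tensors are rational and independent of $\ell$, including $\ell=p$.
\end{abstract}

\section{Introduction}

\subsection{Abelian varieties}

Let $A,A'$ be abelian varieties over a finitely generated field of characteristic $p$. Tate \cite{Tat} and Zarhin \cite{Zar} showed that homomorphisms of $\ell$-adic Tate modules come from $\mathrm{Hom}(A,A')\otimes\Z_\ell$, and de Jong \cite{dJ} proved the counterpart for $p$-divisible groups. In particular, \textit{if $A[p^\infty]\cong A'[p^\infty]$, then $A$ and $A'$ are related by an isogeny of degree prime to $p$.}

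These proofs work with the product $A\times A'$, as does the recent argument of Xie--Yang \cite{XY} over number fields. For two points of an exceptional Shimura variety, no substitute for this product is known.

\subsection{General Shimura varieties}

Let $(G,X)$ be a Shimura datum with $G$ adjoint, $\Q$-simple, and of real rank at least $2$. This includes every simple adjoint datum which is not of abelian type. Fix a neat level $K$ and a sufficiently large prime $p$, and let $S$ be the special fiber of the integral canonical model \cite{BST1,MY}. It carries an $F$-crystal $\M$ with $G$-structure and $\ell$-adic $G$-local systems (see \S4). A map to $S$ has \textit{maximal monodromy} if its geometric $\ell$-adic monodromy is Zariski dense in $G$.

Bakker--Shankar--Tsimerman \cite{BST2} observed that a map $x$ from a curve over a finite field to $S$ is determined by $x^*\M$ up to finitely many possibilities. They deduced a Shafarevich theorem for generically ordinary maps. We prove the accompanying isogeny theorem, with no condition on the Newton stratum.

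\begin{theorem}\label{thm:main}
Let $B$ be a smooth geometrically connected variety over a finite field, and let $x,y:B\to S$ be morphisms, with $x$ of maximal monodromy. Suppose that $g:x^*\M\to y^*\M$ is an isomorphism of $F$-crystals with $G$-structure. Then $(x,y)$ factors through the image of a prime-to-$p$ Hecke correspondence, and $g$ is induced by that correspondence.
\end{theorem}

\begin{corollary}\label{cor:torelli}
If moreover $x$ and $y$ pull the prime-to-$p$ Hecke tower back to isomorphic $K^p$-torsors, then $x=y$.
\end{corollary}

The closest earlier result that we know for exceptional Shimura varieties is the version of Tate's theorem in \cite{BST1}, which concerns ordinary points over finite fields. Over function fields, Theorem \ref{thm:main} is an algebraicity statement of the kind conjectured by Chai and by Jiang \cite{Jia} for ordinary abelian varieties.

\begin{remark}
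We do not treat number fields or smaller monodromy groups. If one only assumes that the $\ell$-adic local systems are isomorphic, one obtains an isomorphism of $F$-\textit{iso}crystals, and must change the lattice by a $p$-Hecke correspondence before applying Theorem \ref{thm:main}. For generically ordinary curves this step is the subject of \cite[\S7]{BST2}. We do not address it here.
\end{remark}

\subsection{Proof outline}

By Serre--Tate theory, it is enough to show that $g$ is induced by a Hecke correspondence at one closed point $c$. We do this in two steps:
\begin{enumerate}
\item For suitable $c$, there is a $\Q$-torus $T$ and a dense coset of $T(\Q)$ in $T(\Q_p)$ such that $g_c\circ t$ is induced by a Hecke correspondence for all $t$ in the coset near $1$.
\item Any such $t$ lies in $T(\Q)$. Hence the coset contains $1$.
\end{enumerate}
Step (1) adapts Tate's argument and the CM lifting methods of \cite{Kis,KMS,BST1}. General CM lifting and uniformization results have been announced by Lee--Madapusi (see \cite{MY}); we prove what we need.

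Step (2) is the main difficulty. The element $t$ compares two tensors, each invariant under the monodromy of a subvariety of $S\times S$, at a point where the subvarieties meet. We consider the ring $R\subset\A_f$ of all such comparisons, for all compatible systems at once, and prove that $R=\Q$ (Theorem \ref{thm:rational}).

To do so, we realize an element of $R$ near $1$ as the self-intersection of a twisted divisor class on a surface. The orthogonal complement of this class has big monodromy, so its discriminant can be read off from the Pfaffian of a Frobenius element. This shows that the element is a rational number times the square of \textit{another element of $R$}. Class field theory converts this infinite $2$-divisibility into rationality.

The relation between Frobenius and discriminants modulo squares is classical; see for instance \cite{EJ}. The monodromy computation follows Katz \cite{Kat}. Theorem \ref{thm:rational} is close in spirit to the question whether Andr\'e's motivated cycles \cite{And} have rational intersection numbers in characteristic $p$.

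\subsection{Outline}
In \S2 we state the rationality theorem and reduce it to a statement about squares, which we prove in \S3. In \S4 we collect background on Shimura varieties. Step (1) occupies \S5, and \S6 completes the proof.

\section{Local Systems and Invariant Tensors}

Let $k=\overline{\F}_p$. Varieties are quasi-projective over $k$. Varieties and sheaves come with models over a finite field $\F_q$, which we enlarge freely. \textit{Invariants} always means geometric invariants, that is, horizontal sections when $\ell=p$.

\begin{definition}
A \textit{system} $\W$ on a smooth connected variety consists of a lisse $\Q_\ell$-sheaf $\W_\ell$ for each $\ell\ne p$ and an overconvergent $F$-isocrystal $\W_p$. Each is pure of weight $0$ and carries a perfect symmetric pairing, and the characteristic polynomials of Frobenius are rational and independent of $\ell$, including $p$. A system is \textit{strongly irreducible} if $\mathrm{End}(\W)$ has one-dimensional invariants on every connected finite \'etale cover.
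\end{definition}

We use the six operations, weights, and the independence of $\ell$ of intermediate extensions \cite{Del,Fuj}, together with their $p$-adic versions \cite{AC}. We also use the following facts.
\begin{itemize}
\item[(F1)] Systems are geometrically semisimple. The dimension of the invariants is independent of $\ell$, and the pairing is nondegenerate on them \cite{Del,AC}.
\item[(F2)] Being unramified, or unipotent, along a boundary divisor is independent of $\ell$. Every system becomes \textit{unipotent at infinity} on a finite \'etale Galois cover: its pullback to any smooth variety is then unipotent along any normal crossings boundary \cite{Ked}.
\item[(F3)] Choose a monodromy-stable lattice in each $\W_\ell$, $\ell\neq p$. For almost all $\ell$, the orthogonal projector onto the invariants preserves the lattice. This follows from the residual semisimplicity theorems of \cite{BGP,Cad}.
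\end{itemize}

\begin{definition}
A \textit{line} consists of a smooth connected variety $D$, maps $\phi_i:D\to B_i$, and strongly irreducible systems $\W_i$ on $B_i$ for $1\le i\le m$, such that $\bigotimes\phi_i^*\W_i$ has one-dimensional invariants on every connected finite \'etale cover of $D$. Let $s=(s_\ell)$ be generators. For $d,d'\in D(k)$, the tensor
\[ P(d,d')=s(d)\otimes s(d')/\ip ss \]
is independent of the generators. We call its $2m$ tensor factors \textit{legs}.

A \textit{contraction} is an element of $\prod_\ell\Q_\ell$ obtained as follows: take finitely many such tensors, group all the legs into pairs which are stalks of the same system at the same point, and apply the pairings. A \textit{cosine} is a contraction of a single $P(d,d')$ in which every leg at $d$ is paired with a leg at $d'$. We write $R$ for the $\Q$-algebra spanned by all contractions.
\end{definition}

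For $\ell=p$ the invariants form a self-dual $F$-isocrystal of rank one over $k$. So $s_p$ can be chosen fixed by Frobenius, and contractions do take values in $\Q_p$. External products of lines are lines.

\begin{theorem}\label{thm:rational}
$R=\Q$. That is, every contraction is a rational number independent of $\ell$.
\end{theorem}

\begin{lemma}\label{lem:cos}\hfill
\begin{enumerate}
\item Let $\W$ be strongly irreducible and $b$ an $\F_q$-point whose Frobenius $\varphi_b$ has nonzero trace. If copies of $\varphi_b\in\W_b\otimes\W_b$ are allowed among the tensors of a contraction, the result still lies in $R$.
\item Every contraction is a rational multiple of a cosine, and the negative of a cosine is a cosine.
\item Given cosines $g_1,\dots,g_n$, there is a line $(\phi:D\to B,\W)$ with $m=1$ and $\W$ unipotent at infinity, and there are $2n$ distinct points $d_i,d_i'$ of $D$, such that $\phi(d_i)=\phi(d_i')$ and $g_i=\ip{s(d_i)}{s(d_i')}/\ip ss$.
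\item $R\subset\A_f$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{(1):} The identity and the $q$-power Frobenius of the base define a line with $P(b,b)=\varphi_b\otimes\varphi_b/\mathrm{rk}\,\W$, after ordering the legs suitably. Contract the second factor with itself.

\textbf{(2):} Taking products, we may assume that the contraction $\kappa$ involves a single $P(d,d')$. Number its pairs so that the $j$-th consists of stalks of $\W_j$, at a point $b_j$. Let $\iota_j\in\W_j\otimes\W_j$ be the identity tensor. Consider the line $s\otimes s\otimes\iota_1\otimes\dots\otimes\iota_m$ on $D^2\times\prod B_j$, and the points $e=(d,d',(\phi_j(d))_j)$ and $e'=(d,d,(b_j)_j)$. Pair the legs of $s\otimes s$ at $e$ with those of the $\iota_j$ at $e'$ as prescribed by $\kappa$. Pair $\iota_j$ at $e$ with the two $j$-th legs of $s\otimes s$ at $e'$. The resulting cosine is $\kappa/\prod\mathrm{rk}\,\W_j$.

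Next let $\W=\mathrm{Sym}^2H^1(1)$ for a non-isotrivial family of elliptic curves. Then $\W^{\otimes3}$ gives a line with an alternating generator, so $-1$ is a cosine. Products of cosines are cosines.

\textbf{(3):} Taking products, we may assume that all the $g_i$ come from one line $(D,\phi_j,\W_j)$. Choose covers $B_j'\to B_j$ as in (F2), using the same cover for equal systems. Let $\Gamma$ be the finite group acting on $B'=\prod B_j'$ which is the semidirect product of the Galois groups with the permutations of equal factors. Let $E$ be a smooth connected projective variety of positive dimension with a free action of $\Gamma$ \cite{Ser}, and put $B=(B'\times E)/\Gamma$.

The system $\boxtimes\W_j$ descends to a strongly irreducible system $\W$ on $B$. It is unipotent at infinity, because the cover $B'\times E\to B$ is pulled back from the proper variety $E/\Gamma$. Replace $D$ by a component of $(D\times_{\prod B_j}B')\times E$. Lifts of $d_i$ and $d_i'$ have images in $B'$ which differ by an element of $\Gamma$ lying over the permutation that defines $g_i$. Choose their $E$-coordinates to differ by the same element, and to be otherwise general.

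\textbf{(4):} In the notation of (3), $g_i^2=\tr(\Pi_{d_i}\Pi_{d_i'})$, where $\Pi$ is the projector onto the invariants of $\phi^*\W$. Apply (F3) on $D$ to lattices pulled back from $B$.
\end{proof}

We prove the following in \S3.

\begin{proposition}\label{prop:square}
Let $g_1,\dots,g_n\in R$. For all rational numbers $\epsilon_i$ of sufficiently small absolute value,
\[ 1+\textstyle\sum\epsilon_ig_i\in\Q^\times\cdot(R^\times)^2. \]
\end{proposition}

\begin{proof}[Proposition \ref{prop:square} $\Rightarrow$ Theorem \ref{thm:rational}]
For $f\in\A_f^\times$ put $n(f)=\prod\ell^{v_\ell(f_\ell)}$, and let $\theta(f)$ be the class of $f_2/n(f)$ in $\Z_2^\times/\{\pm1\}\cong\Z_2$. Up to sign, $\theta$ is the Artin map of the cyclotomic $\Z_2$-extension. So it kills $\Q^\times$, and it sends norms of finite id\`eles of the totally real layer $F_a$ of degree $2^a$ into $2^a\Z_2$. Let $\Theta$ be the closure of $\theta(R^\times)$.

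Fix $f\in R^\times$ and $a\geq1$. For a large rational number $r$ we have $f-r\in\Q^\times(R^\times)^2$. Put $P_0(X)=X(X-r)^{2^a-1}$. Since $F_a$ is dense in $F_a\otimes\mathbb R$, there are $\alpha\in F_a$ whose characteristic polynomial $P$ is arbitrarily close to $P_0$. Applying the proposition to the fixed elements $f^j/P_0(f)$, $0\le j<2^a$, we can arrange that $P(f)/P_0(f)\in\Q^\times(R^\times)^2$. Then
\[ P(f)\in f\cdot\Q^\times(R^\times)^2 . \]
As $P(f)$ is the norm of the id\`ele $f-\alpha$, we get $\theta(f)\in2^a\Z_2+2\Theta$. Since $a$ and $f$ are arbitrary, $\Theta=2\Theta$, and so $\Theta=0$. Thus $f_2=\pm n(f)$ for all $f\in R^\times$.

Now let $g\in R$. Then $1+\epsilon g\in R^\times$ for small rational $\epsilon$, so $g_2\in\Q$. Subtracting $g_2$, assume that $g_2=0$. Then $n(1+\epsilon g)=1$, so $1+\epsilon g_\ell\in\Z_\ell^\times$ for all $\ell$ and all small rational $\epsilon$. Such $\epsilon$ can be $\ell$-adically arbitrarily large, so $g_\ell=0$.
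\end{proof}

\section{Double Covers of Surfaces}

In this section we prove Proposition \ref{prop:square}. By Lemma \ref{lem:cos}(2), it suffices to show that for cosines $g_1,\dots,g_n$ there is an integer $r>0$ such that
\begin{equation}\label{eq:u}
u:=1-\frac{2}{rN}\sum m_ig_i\ \in\ \Q^\times(R^\times)^2\qquad\text{for all integers }N\ge1,\ 0\le m_i\le N.
\end{equation}
We use the notation of Lemma \ref{lem:cos}(3).

\subsection{The surface}

Choose a smooth connected affine curve $C^\circ\to D$ through the points $d_i,d_i'$, whose monodromy for some $\ell\ne p$ has finite index in that of $D$ \cite[Theorem 2.15]{Dri}. By (F1), $s$ spans the invariants on every connected cover of $C^\circ$. After passing to a cover, its completion $C$ dominates an ordinary elliptic curve. Then $C$ has connected \'etale covers of every degree.

Take three copies of $C^\circ$. In the first, glue $d_i$ to $d_i'$ for each $i$. Glue the first copy to the second at one further point of $C^\circ$, and the second to the third at another. This nodal curve maps to $B$. Embed it in some $B\times\A^M$, together with a disjoint smooth curve on which $\W$ is strongly irreducible. By \cite{AK}, both lie on a smooth connected surface $Y_0^\circ\subset B\times\A^M$.

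Compactify to a smooth projective surface $Y_0$ with strict normal crossings boundary, such that the closure $Z_0=C_1\cup C_2\cup C_3$ of the nodal curve meets the boundary transversally at smooth points. After blowing up general points of $Z_0$, we may assume that $Z_0$ is negative definite. Fix a very ample $L_0$ such that $L_0^2(-\sum_{j\in J}C_j)$ is very ample for every $J\subset\{1,2,3\}$. Put
\[ r_j=2L_0\cdot C_j-\deg N_j>0,\qquad r=r_1, \]
where $N_j$ is the normal bundle of the immersion $C\to Y_0$ with image $C_j$.

Now fix $N$ and the $m_i$, and let $\tilde C\to C$ be a connected \'etale cover of degree $N$. We build a finite \'etale cover $Z'\to Z_0$ of degree $2N$. Over $C_1$ take $\tilde C$ and $N$ copies of $C$. Over each of $C_2,C_3$ take $2N$ copies of $C$. Over each node, match the points on the two branches by a bijection. Over the $i$-th node of $C_1$, choose the bijection so that exactly $m_i$ pairs have both points on $\tilde C$. Let $Z=Z_1\cup Z_2\cup Z_3\subset Z'$ be a connected chain with $Z_j$ irreducible over $C_j$ and $Z_1$ the image of $\tilde C$.

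Over $k$, a negative definite curve on a smooth projective surface can be contracted to a point of a projective surface \cite[Theorem 2.9]{Art}. Contract $Z_0$. By proper base change over the henselization of its image, $Z'\to Z_0$ extends to an \'etale map $Y'\to Y_0$. Let $\rho:Y\to Y_0$ be a smooth projective compactification of the component of $Y'$ containing $Z$, such that the complement $\partial$ of $Y^\circ=\rho^{-1}(Y_0^\circ)$ has strict normal crossings. The system $\W$ is geometrically irreducible on $Y^\circ$ and unipotent along $\partial$. The map $\rho$ is \'etale along $Z$, and this will make $r$ independent of $N$.

\subsection{The family}

The curve $Z$ is also negative definite. Let $H$ be the pullback to $Y$ of a sufficiently ample bundle on its contraction, and put $L=\rho^*L_0\otimes H$. Then $L$ defines an unramified map to projective space, and the sections of $L^2(-Z)$ separate $1$-jets at any $200$ points of $Y\setminus Z$. Fix a general $a\in H^0(L)$. Its divisor is smooth, and meets $Z$ and $\partial$ transversally at general points.

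For $F\in A:=H^0(L^2)$ consider the double cover
\[ Y_F:\ w^2+aw=F \]
of $Y$, with its involution $w\mapsto-w-a$. Let $A^\circ\subset A$ be the open set where $Y_F$ is smooth, each component of $\partial$ has smooth preimage, and the cover is \'etale over the crossings of $\partial$. For $J\subset\{1,2,3\}$, let $A_J\subset A$ be the subspace of sections vanishing on $Z_j$ for $j\in J$, and put $U_J=A_J\cap A^\circ$.

Each $U_J$ is nonempty. It is enough to see this for $J=\{1,2,3\}$. Away from $Z$ it is Bertini's theorem. Along $Z$ we only need $dF\neq0$ at the zeros of $a$, and a general section pulled back from $Y_0$, multiplied by a general section of $H^2$, has this property.

Let $\mathcal K$ be the intermediate extension of $\W$ to $Y$, normalized so that $\mathcal K|_{Y^\circ}=\W$. Let $\cH'$ be the family of anti-invariant parts $H^2(Y_F,\mathcal K)^-(1)$, for $F\in A^\circ$.

This is a system. Indeed, the total space of the family over $A$ is smooth over $Y$. So the pullback of $\mathcal K$ to it is pure, self-dual and compatible, and the same holds for its direct image on $A$. For $\ell\ne p$ the direct image is lisse on $A^\circ$, because $\W$ is tame along a relative normal crossings divisor. For $\ell=p$ its constituents are intermediate extensions of companions of these lisse sheaves, and so are lisse on $A^\circ$ by (F2).

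\begin{lemma}\label{lem:mono}
On $U_J$ the invariants of $\cH'$ have dimension $|J|$. Their orthogonal complement $\cH_J$ has rank at least $5$, and for $\ell\neq p$ its geometric monodromy group contains the special orthogonal group.
\end{lemma}

\begin{proof}
Let $t(y)\in\Q$ be the trace of Frobenius on $\mathcal K_y$, and let $e_F(y)+1$ be the number of $\F_q$-points of $Y_F$ over $y$. The trace of Frobenius on $R\Gamma(Y_F,\mathcal K)^-(1)$ is
\[ q^{-1}\sum_{y\in Y(\F_q)}e_F(y)t(y). \]
Take $F$ in a small dense open subset of $A_J$. For $j\in J$ the cover splits over $Z_j$, so $Z_j$ contributes $1+O(q^{-1/2})$, the main term coming from $s$. Over every other component of $Z\cup\partial$, the cover is ramified at a point where the restriction of $\mathcal K$ is lisse. This is an open condition, and it holds when $F$ has a simple zero along the component at a zero of $a$. These components therefore contribute $O(q^{-1/2})$ by \cite{Del}. So do the crossings of $\partial$, where $\mathcal K$ has weights at most $1$.

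Let $\Sigma(F)$ be the contribution of $Y^\circ\setminus Z$. As $F$ ranges over $A_J(\F_q)$, any $200$ of the $e_F(y)$ are independent. They have mean $0$ and, away from $a=0$, variance $1+O(q^{-1})$. The $t(y)$ are bounded, and $q^{-2}\sum t(y)^2\to1$ because $\W$ is self-dual and geometrically irreducible. Expanding powers, we find that the moments of $\Sigma$ of order at most $200$ tend to those of a standard Gaussian as $q\to\infty$. By Cauchy--Schwarz, restricting $F$ to a dense open subset does not change the limits in orders at most $100$.

By purity and Deligne's equidistribution theorem, the bounded second moment excludes anti-invariant cohomology in degrees above $2$, and duality excludes it in degrees below $2$. So the trace on $\cH'$ is $|J|+\Sigma+O(q^{-1/2})$. The first moment gives the first claim. The higher moments show that $\cH_J^{\otimes2m}$ has $(2m-1)!!$ independent invariants for $m\le50$. Since $99!!>4^{100}$, the rank is at least $5$. Finally, for $b\ge5$ a reductive subgroup of $\mathrm O_b$ with eighth moment $105$ contains $\mathrm{SO}_b$ \cite[Theorem 1.4]{GT}.
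\end{proof}

\subsection{Cycle classes and Pfaffians}

Since $\W$ is unipotent along $\partial$ and $Z$ is transversal to $\partial$, the section $s$ extends to a section of $\mathcal K$ on the normalization $\tilde Z_j$ of $Z_j$. If $F$ vanishes on $Z_j$, then $w=0$ and $w=-a$ define two immersions $\nu^\pm:\tilde Z_j\to Y_F$. The Gysin classes
\[ z_j=\nu^+_*s-\nu^-_*s \]
form an invariant section of $\cH'$ on $U_{\{j\}}$.

The two immersions meet transversally in $L\cdot Z_j$ points. By adjunction, the normal degree of each is that of $\tilde Z_j\to Y$ minus $L\cdot Z_j$. A node of $Z_1$ over the $i$-th node of $C_1$ adds $2\ip{s(d_i)}{s(d_i')}$ to the self-intersection of each of $\nu^\pm_*s$. Since $\rho$ is \'etale along $Z$, we obtain, in units of $\ip ss$,
\begin{equation}\label{eq:gram}
\begin{gathered}
\ip{z_1}{z_1}=-2Nr+4\textstyle\sum m_ig_i=-2Nr\,u,\qquad \ip{z_j}{z_j}=-2r_j\quad(j=2,3),\\
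\ip{z_1}{z_2}=\ip{z_2}{z_3}=2,\qquad\ip{z_1}{z_3}=0.
\end{gathered}
\end{equation}

Choose $J=\emptyset$ or $J=\{3\}$ so that $\cH:=\cH_J$ has odd rank $b=2m+1$. This system is strongly irreducible. For $i=1,2$, let $w_i$ be the projection of $z_i$ to $\cH$, defined on $U_i:=U_{J\cup\{i\}}$. By \eqref{eq:gram} we have $w_1=z_1$, $\ip{w_1}{w_2}=2\ip ss$, and $\ip{w_2}{w_2}\in\Q\ip ss$. In particular $w_i\ne0$. By Lemma \ref{lem:mono}, $w_i$ generates a line on $U_i$, so $\ip{w_i}{w_i}\neq0$ for each $\ell$.

As $b$ is odd, the $\mathrm{SO}_b$-invariants of $\cH^{\otimes b}$ are spanned by a volume form $\delta$. So $\delta$ generates a line on an \'etale cover of $U_J$ of degree at most $2$.

By Lemma \ref{lem:mono} and Chebotarev, there is a point $e_i\in U_i$ whose Frobenius $\varphi_i$ fixes $w_i$, has nonzero trace, and has no eigenvalue $\pm1$ on $w_i^\perp$. Put $\mathrm{Pf}_i=\ip{\delta(e_i)}{w_i\otimes\varphi_i^{\otimes m}}$. Only the alternating part $(\varphi_i-\varphi_i^{-1})/2$ of $\varphi_i$ contributes to it, and the square of a Pfaffian is a determinant. Hence
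\[ \mathrm{Pf}_i^2=c_b\,\ip\delta\delta\,\ip{w_i}{w_i}\,\det\bigl(\varphi_i-\varphi_i^{-1}\mid w_i^\perp\bigr), \]
where $c_b\in\Q^\times$ depends only on $b$. The determinant is a nonzero rational number independent of $\ell$.

Choose $e_0\in U_1\cap U_2$. Contract the tensors $P(e_1,e_2)$ for $\delta$ and $P(e_i,e_0)$ for $w_i$ with the copies of $\varphi_1,\varphi_2$. By Lemma \ref{lem:cos}(1),
\[ \lambda:=\frac{\mathrm{Pf}_1\,\mathrm{Pf}_2\,\ip{w_1}{w_2}}{\ip\delta\delta\ip{w_1}{w_1}\ip{w_2}{w_2}}\in R . \]
Moreover
\[ \lambda^2\in\Q^\times\frac{\ip{w_1}{w_2}^2}{\ip{w_1}{w_1}\ip{w_2}{w_2}}=\Q^\times u^{-1}. \]
Since $u\in R$, the element $\lambda$ is a unit of $R$. This proves \eqref{eq:u}, and with it Proposition \ref{prop:square} and Theorem \ref{thm:rational}. \qed

\section{Background: Shimura Varieties}

We return to the setting of Theorem \ref{thm:main}, and regard $S$ as a variety over $k$. Let $\cG/\Z_p$ be the reductive model with $K_p=\cG(\Z_p)$, and let $\mu$ be the Hodge type of $\M$. From now on, \textit{crystal} means $F$-crystal with $\cG$-structure of type $\mu$. For $p$ sufficiently large we have the following.

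\begin{itemize}
\item[(S1)] The integral model is smooth, its prime-to-$p$ tower is \'etale, and $G(\A_f^p)$ acts on the tower. The $p$-adic local system is crystalline, with crystal $\M$ \cite{BST1,EG}. So for $h\in G(\A_f^p)$ the correspondence $T_h$ has finite \'etale projections $p_1,p_2$ to $S$, and carries an isomorphism $\eta:p_1^*\M\to p_2^*\M$. We call the fibers of $\eta$ \textit{Hecke isomorphisms}.
\item[(S2)] $\M[1/p]$ is overconvergent. At each closed point, the semisimple conjugacy class of Frobenius in $G$ is rational and independent of $\ell$, including $p$ \cite{KP,HKKP}.
\item[(S3)] A map to $S$ from a punctured curve extends over the puncture if its $\ell$-adic local monodromy there is finite \cite[\S2]{BST1}.
\item[(S4)] (Serre--Tate theory.) The completion of the integral model at $z\in S(k)$ is the universal deformation space of the $(\cG,\mu)$-aperture at $z$, compatibly with prime-to-$p$ Hecke operators \cite[Theorem D]{MY}. Over $k$ and over $k[[s]]$, apertures are the same as crystals \cite{IKY}. In particular, formal arcs in $S$ through $z$ correspond bijectively to deformations of $\M_z$ over $k[[s]]$.
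\end{itemize}

Let $V$ be the tensor product of the adjoint representations of the simple factors of $G_{\overline\Q}$. It is defined over $\Q$, faithful, orthogonal and absolutely irreducible. Its weights include $0$ and all the roots. Let $\V$ be the associated local systems. On any component of $S$ receiving a map of maximal monodromy, $\V$ is pure by \cite{Laf}, and so is a strongly irreducible system.

\subsection{Hecke correspondences}

\begin{lemma}\label{lem:ladic}
In Theorem \ref{thm:main}, $x$ and $y$ have maximal monodromy for every $\ell\ne p$. Their $G(\Q_\ell)$-local systems are isomorphic, by an isomorphism which is unique on every connected finite \'etale cover.
\end{lemma}

\begin{proof}
A reductive subgroup of $G$ with the same invariants as $G$ in every representation equals $G$. So maximality is independent of $\ell$, by (F1). By (S2) and Chebotarev, the pullbacks under $x$ and $y$ of any representation of $G$ have the same semisimplification. Hence $y$ has maximal monodromy, and the monodromy group of $(x,y)$ is the graph of an automorphism of $G$ fixing every irreducible representation. Such an automorphism is conjugation by a unique element, which therefore lies in $G(\Q_\ell)$.
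\end{proof}

\begin{lemma}\label{lem:propagate}
Let $u,u':P\to S$ be maps from a smooth connected variety, and $g:u^*\M\to u'^*\M$ an isomorphism. If $g$ is a Hecke isomorphism at one point, then on a connected finite \'etale cover $(u,u')$ lifts to some $T_h$, with $\eta$ pulling back to $g$. In particular, $g$ is a Hecke isomorphism at every point.
\end{lemma}

\begin{proof}
Say $g_e=\eta_d$ with $d\in T_h(k)$. Work on the component of $P\times_{u,p_1}T_h$ through $(e,d)$. There $g\eta^{-1}:p_2^*\M\to u'^*\M$ is the identity at $(e,d)$. By (S4), $p_2$ and $u'$ agree on every formal arc through this point, and hence everywhere. Then $g\eta^{-1}$ is a horizontal automorphism which is trivial at a point, so it is trivial.
\end{proof}

\subsection{Generic points}

\begin{definition}
A point of $S(k)$ with Frobenius class $\pi$ is \textit{generic} if
\begin{enumerate}
\item $\chi(\pi)/\chi'(\pi)$ is not a root of unity for distinct weights $\chi,\chi'$ of $V$, and
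\item the image of $\mathrm{Gal}(\overline\Q/\Q)$, acting on the weights through the numbers $\chi(\pi)$, contains the Weyl group.
\end{enumerate}
\end{definition}

Neither condition changes when $\pi$ is replaced by a power. By (1), the centralizer of each power of $\pi$ is a maximal torus.

\begin{lemma}\label{lem:exist}
If $x:B\to S$ has maximal monodromy, then $x(c)$ is generic for some $c\in B(k)$.
\end{lemma}

\begin{proof}
We argue as in \cite{PR}. For each conjugacy class $w$ of the Weyl group, choose a different prime $\ell_w\neq p$ at which $G$ splits. The monodromy is open in each $G(\Q_{\ell_w})$, and hence in their product. The elements of $G(\Q_{\ell_w})$ near $1$ which satisfy (1) and lie in an unramified torus of type $w$ form a nonempty open set. By Chebotarev, some Frobenius lies in all of these sets. Its Galois group meets every conjugacy class of the Weyl group, and so contains the Weyl group.
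\end{proof}

The next lemma goes back to Klyachko \cite{Kly}.

\begin{lemma}\label{lem:hasse}
Let $T\subset G$ be a maximal torus whose Galois group contains the Weyl group. Then $T$-torsors satisfy the Hasse principle and weak approximation.
\end{lemma}

\begin{proof}
By Weil restriction we may take $G$ absolutely simple over a number field. Let $Q\subset P$ be the root and weight lattices, so that $X^*(T)=Q$. The Galois group is $\Gamma=W\rtimes\Delta$, with $\Delta$ a group of diagram automorphisms. Put $M=Q\otimes\Q/\Z$. By \cite{San}, it suffices to show that a class $c\in H^1(\Gamma,M)=H^2(\Gamma,Q)$ vanishes if it vanishes on every cyclic subgroup.

For a simple reflection $s_i$ we have $c(s_i)\in\alpha_i\otimes\Q/\Z$. The simple coroots map $M$ onto $(\Q/\Z)^{\mathrm{rk}\,G}$. So after subtracting a coboundary, $c$ vanishes on every $s_i$, and comes from $H^1(\Delta,M^W)=H^1(\Delta,P/Q)$.

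This group vanishes unless $\Delta=\langle\sigma\rangle$ has order $2$ and the type is $A_{2n-1}$ or $D_{2n+1}$. In those cases its nonzero class sends $\sigma$ to a generator of $P/Q$. A generator has coefficient $1/2$ on a simple root fixed by $\sigma$. So it does not lie in $(\sigma-1)M$, and the class is nonzero on $\langle\sigma\rangle$.
\end{proof}

\section{Points over Finite Fields}

Let $z\in S(k)$ be generic. Let $J_z$ be the automorphism group of the $G$-isocrystal $\M_z[1/p]$, and let $T_z\subset J_z$ be the maximal torus centralizing Frobenius. Let $X_z$ be the affine Deligne--Lusztig variety of crystals inside $\M_z[1/p]$. It is separated, and its irreducible components are perfections of projective varieties \cite{Zhu,BS}.

\subsection{Automorphisms and lattices}

The following is Tate's argument, in the form used in \cite{BST1}.

\begin{lemma}\label{lem:tate}
Let $\tilde z$ lift $z$ to the prime-to-$p$ tower. There is $\gamma\in G(\A_f^p)$ fixing $\tilde z$ such that, for some $\ell$, the centralizer of $\gamma_\ell$ is a maximal torus. It acts on $\M_z$ by an element $\gamma_p\in T_z(\Q_p)$, which can be taken arbitrarily close to $1$.
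\end{lemma}

\begin{proof}
Let $z\in S(\F_q)$, with Frobenius $\varphi\in K^p$. Choose $\ell$ such that the centralizer of $\varphi_\ell$ is split, and let $\lambda$ be the value at $\ell$ of a regular cocharacter of this torus. All the points $\tilde z\lambda^n$ map to the finite set $S(\F_q)$. So $\tilde z\lambda^n=\tilde z\lambda^{n'}\kappa$ for some $n\neq n'$ and $\kappa\in K^p$.

Apply Frobenius to this equation. Since $K^p$ acts freely, $\kappa$ commutes with $\varphi$. Thus $\gamma=\lambda^{n'}\kappa\lambda^{-n}$ fixes $\tilde z$, and $\gamma_\ell$ is $\lambda^{n'-n}$ times a compact element of the torus. All powers of $\gamma_\ell$ therefore have this torus as their centralizer. Finally, $\gamma_p$ commutes with a power of Frobenius and lies in the compact group $\mathrm{Aut}(\M_z)$. Replace $\gamma$ by a power.
\end{proof}

\begin{lemma}\label{lem:curves}
Let $(P,o)$ be a pointed smooth connected projective curve. Let $\D$ be a crystal on $P$ inside the constant isocrystal $\M_z[1/p]$, with $\D_o=\M_z$. Then there are a finite cover $(P',o')\to(P,o)$, a map $u:(P',o')\to(S,z)$, and an isomorphism $u^*\M\cong\D_{P'}$ which is the identity at $o'$. The geometric $\ell$-adic monodromy of $u$ is trivial for every $\ell$.
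\end{lemma}

\begin{proof}
By (S4), $\D$ defines an arc $\hat u:\mathrm{Spec}\,\hat{\mathcal O}_{P,o}\to S$. Let $W\subset P\times S$ be the Zariski closure of its graph. Choose $\gamma$ as in Lemma \ref{lem:tate}, with $\gamma_p$ so close to $1$ that it preserves $\D$. Then $\gamma$ fixes $\hat u$, so $(\hat u,\hat u)$ lifts to $T_\gamma$.

It follows that on a finite cover of $W$, the $\ell$-adic monodromy commutes with $\gamma_\ell$. The geometric monodromy is thus abelian, and hence finite \cite[1.3.8]{Del}. By (F1), there is a smooth connected $W'$, dominant and generically finite over $W$, on which $\M[1/p]$ is constant.

The generic point of the arc lifts, after a field extension, to a point over the generic point of $W'$. There we have two trivializations of the isocrystal. They differ by an element of $J_z(\Q_p)$, so we may assume that they agree. Now $\M$ and $\D$ define two maps $W'^{\mathrm{perf}}\to X_z$ which agree generically. Hence $\M=\D$ on $W'$.

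In particular $\M$ is constant on the fibers of $W'\to P$. By (S4), these fibers have finite image in $S$. So $W'$ is a curve, and we let $P'$ be its completion. The map to $S$ extends to $P'$ by (S3). The isocrystal stays constant on $P'$, and $\M=\D$ there because $X_z$ is separated. Take for $o'$ the center of the lifted arc. The last claim follows from (F1).
\end{proof}

Every irreducible curve in $X_z$ is the image of such a pair $(P,\D)$. Indeed, a family of lattices depends only on finitely many Witt coordinates. So it descends from the perfection after a Frobenius pullback, and it is stable under the connection after further pullbacks.

\begin{lemma}\label{lem:cm}
Every connected component of $X_z$ contains a crystal whose deformation space has a characteristic zero point fixed by an open subgroup of $T_z(\Q_p)$.
\end{lemma}

\begin{proof}
Since $G_{\Q_p}$ is quasi-split, $T_z$ has a cocharacter of type $\mu$ whose Galois average is the Newton cocharacter \cite[\S1.1]{KMS}. The associated filtration is admissible \cite[1.21]{RZ} and fixed by $T_z$.

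The local Shimura variety of level $K_p$ is a covering space of the admissible locus with fibers $G(\Q_p)/K_p$ \cite{SW}, and the admissible locus is geometrically connected \cite{GL}. So the fiber over our filtration meets every connected component, and each of its points has open stabilizer in $T_z(\Q_p)$. The specialization map to $X_z$ is continuous and surjective, and its fibers are the generic fibers of the deformation spaces \cite{Gle,Ito}. The claim follows.
\end{proof}

\subsection{Hecke isomorphisms}

\begin{proposition}\label{prop:finite}
Let $z,z'\in S(\F_q)$ be generic points whose Frobenii are conjugate in $G(\Q_\ell)$ for all $\ell\ne p$, and let $g:\M_z\to\M_{z'}$ be an isomorphism over $\F_q$. Then there exist
\begin{itemize}
\item a maximal torus $T\subset G$ and an element $\pi\in T(\Q)$,
\item an identification $T_{\Q_p}=T_z$, respecting the weights of $V$, under which $\pi$ is a power of Frobenius,
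\item a dense coset $\Xi$ of $T(\Q)$ in $T(\Q_p)$,
\end{itemize}
such that $g\circ t$ is a Hecke isomorphism for every $t\in\Xi$ in some neighborhood of $1$.
\end{proposition}

\begin{proof}
Join $\M_z$ to a crystal as in Lemma \ref{lem:cm} by a chain of curves in $X_z$, and transport the chain to $X_{z'}$ by $g$. Apply Lemma \ref{lem:curves} along the chain on both sides, passing to common covers. We obtain a chain of curves in $S\times S$ starting at $(z,z')$, along which $g$ is an isomorphism of crystals. So is $g\circ t$, for $t\in T_z(\Q_p)$ near $1$. Up to powers, the Frobenius classes do not change along the chain. By Lemma \ref{lem:propagate}, it suffices to prove the proposition at the other end.

We may therefore assume, by (S4), that $z$ has a lift fixed by an open subgroup of $T_z(\Q_p)$. Give $z'$ the lift that corresponds to it under $g$. By Lemma \ref{lem:tate}, the first lift is fixed in the tower by some $\gamma$. Write it as a complex point $[h,a]$, with $h\in X$ and $a\in G(\A_f)$. Then $h$ is fixed by an element of $G(\Q)$ conjugate to $\gamma_\ell$. So $h$ factors through the centralizer of that element, which is a maximal torus $T$.

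By the theory of complex multiplication, a power of Frobenius is given in all realizations by one element $\pi\in T(\Q)$, and $D_{\rm cris}$ identifies $T_{\Q_p}$ with $T_z$. In the same way we obtain $[h',a']$, $T'$ and $\pi'$. The variety
\[ \mathcal T=\{\tau\in G:\tau\pi\tau^{-1}=\pi'\} \]
is a $T$-torsor. We check that it has points at every place.
\begin{itemize}
\item For $\ell\ne p$ this holds by assumption.
\item At $p$, the two lifts have isomorphic $\cG(\Z_p)$-valued local Galois representations. This gives $\tau_p\in\mathcal T(\Q_p)$ with $D_{\rm cris}(\tau_p)=g$ and $\tau_pa_pK_p=a_p'K_p$. It matches the Hodge--Tate cocharacters. Hence every point of $\mathcal T$ conjugates $h$ to $h'$.
\item At infinity, write $h'=\alpha h\alpha^{-1}$ with $\alpha\in G(\mathbb R)$. The elements $\pi$ and $\alpha^{-1}\pi'\alpha$ lie in the compact connected centralizer of $h$. By the previous point they are conjugate in its complexification, and hence in the group itself.
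\end{itemize}
By Lemma \ref{lem:hasse}, $\Xi=\tau_p^{-1}\mathcal T(\Q)$ is a dense coset of $T(\Q)$. Let $t=\tau_p^{-1}\tau\in\Xi$ be close to $1$. Then
\[ [h',a']=[h,a]\cdot a^{-1}\tau^{-1}a', \]
and the $p$-component of $a^{-1}\tau^{-1}a'$ lies in $K_p$. So the two lifts lie on a prime-to-$p$ Hecke correspondence. The resulting Hecke isomorphism is $D_{\rm cris}(\tau)=g\circ t$.
\end{proof}

\section{Main Argument}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $c$ as in Lemma \ref{lem:exist}, and put $z=x(c)$ and $z'=y(c)$. By Lemma \ref{lem:ladic}, Proposition \ref{prop:finite} applies to $g_c$. Choose $t\in\Xi$ close to $1$, so that $g_c\circ t=\eta_d$ for a point $d$ of some $T_h$.

We now have two lines in the sense of \S2. One is $x^*\V\otimes y^*\V$ on $B$. The other is $p_1^*\V\otimes p_2^*\V$ on the component of $T_h$ through $d$. Their generators at $p$ are $g$ and $\eta$, which are overconvergent by \cite{Ked2}. After replacing $\pi$ by a power, it has nonzero trace on $V$. Contract $P(c,c)$ with $P(d,d)$, inserting powers of Frobenius by Lemma \ref{lem:cos}(1). Theorem \ref{thm:rational} gives
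\[ \tr(t\pi^i\mid V)\,\tr(t\pi^j\mid V)\in\Q\qquad\text{for all }i,j\ge0. \]

As $\chi$ runs over the weights of $V$, the algebraic numbers $\chi(\pi)$ are distinct. Inverting a Vandermonde matrix, we find that the products $\chi(t)\chi'(t)$ are algebraic and depend Galois-equivariantly on $(\chi,\chi')$. Take $\chi'$ to be the zero weight. Since the weights generate $X^*(T)$, the map $\chi\mapsto\chi(t)$ is a Galois-equivariant homomorphism $X^*(T)\to\overline\Q^\times$. In other words, $t\in T(\Q)$.

Hence $\Xi=T(\Q)$ contains $1$, and $g_c$ is itself a Hecke isomorphism. The theorem follows from Lemma \ref{lem:propagate}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:torelli}]
On a finite \'etale cover, the lift of $(x,y)$ to $T_h$ identifies the two $G(\A_f^p)$-local systems, with the two $K^p$-torsors in relative position $K^phK^p$. By the uniqueness in Lemma \ref{lem:ladic}, this identification is induced by the given isomorphism of $K^p$-torsors. So $h\in K^p$, and $T_h$ is the diagonal.
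\end{proof}

\end{document}
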